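\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\ms}{\mathfrak{m}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}

\title[Relaxation of the environment seen from a tagged particle]{Diffusive relaxation of the environment seen from a tagged particle in exclusion processes}
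\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider nearest-neighbor exclusion processes on $\Z^d$, $d\ge2$, that are reversible for the Bernoulli measures. No gradient condition is assumed. We prove that the environment seen from a tagged particle relaxes at the optimal rate $t^{-d/4}$ in every $L^p$, $p<\infty$. This solves a problem raised by Giunti and Mourrat for the symmetric exclusion process. We also identify the leading term, which is governed by the sum of the bulk diffusion and self-diffusion matrices. As applications, we obtain a stationary corrector with all moments for $d\ge3$, and a rate for the finite-volume approximation of the self-diffusion matrix.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the exclusion process $(\eta_t)$ on $\Z^d$, $d\ge2$, with generator
\begin{equation}\label{e.lab}
L^\circ F(\eta)=\sum_{b}c_b(\eta)\bigl(F(\eta^b)-F(\eta)\bigr),
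\end{equation}
as observed from one of its particles. The sum runs over the nearest-neighbor edges, and $\eta^b$ is obtained from $\eta\in\{0,1\}^{\Z^d}$ by exchanging the values at the endpoints of $b$. The rates are positive, local and translation invariant, and they make the Bernoulli measures reversible. The choice $c_b\equiv1$ is the symmetric simple exclusion process.

Let $P_t$ be the semigroup of the configuration recentered at a tagged particle, and let $\la\cdot\ra$ be its equilibrium expectation at density $\rho\in(0,1)$. We prove that for every local centered function $f$,
\begin{equation}\label{e.c1}
\text{for every }p\ge1,\qquad \sup_{t\ge1}\,t^{\frac d2}\,\la|P_tf|^{2p}\ra^{\frac1p}<\infty,
\end{equation}
and we find the leading term of $P_tf$. If the equilibrium mean of $f$ has zero derivative in $\rho$, as is the case for the drift of the tagged particle, then
\begin{equation}\label{e.c2}
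\text{for every }p\ge1\text{ and }\eps>0,\qquad \sup_{t\ge1}\,t^{\frac d2+1-\eps}\,\la|P_tf|^{2p}\ra^{\frac1p}<\infty.
\end{equation}

The ergodicity of the environment process is the basis of the Kipnis--Varadhan theorem \cite{KV}, which applies both to tagged particles and to walks among random conductances. For conductances, estimates such as \eqref{e.c1} and \eqref{e.c2} make this theory quantitative. This was shown by Mourrat \cite{M} and, with optimal exponents, by Gloria, Neukamm and Otto \cite{GNO}. Giunti and Mourrat \cite{GM} proved the analogues of \eqref{e.c1} and \eqref{e.c2} for a class of degenerate conductances. They presented their work as a step towards the relaxation of the environment of a tagged particle in symmetric exclusion. Giunti, Y.~Gu and Mourrat \cite{GGM1} later obtained a diffusive upper bound on the transition probability of the position of this particle. To our knowledge, \eqref{e.c1} has not been proved before, even for $p=1$ and $c_b\equiv1$.

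Much more is known in a fixed frame. Simple exclusion was treated in \cite{BZ,FGL}. Janvresse, Landim, Quastel and Yau \cite{JLQY} found the exact asymptotics of the variance for zero-range processes, and nearly optimal bounds for other models appear in \cite{LY,CCR}. The result closest to ours is that of C.~Gu and Yang \cite{GY}, who found the asymptotics of the variance for the semigroup of \eqref{e.lab}. The sharp results in this list use either duality or the replacement of $f$ by an average of its translates. Neither tool is available for the process seen from the particle: its generator does not preserve the degree of polynomials, and it does not commute with translations.

Our proof does not use heat kernel bounds. It is a compactness argument in the spirit of Avellaneda and Lin \cite{AL}, carried out in Fock space. If $P_tf$ decayed too slowly, a sequence of rescalings would converge to a non-zero solution of a homogenized equation, concentrated at the origin at time zero. We classify these solutions, and exclude them using the conservation of the number of particles. Higher moments then follow from hypercontractivity.

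Several ingredients come from earlier work. Lemma~\ref{l.loc} adapts the cutoff estimate of \cite{JLQY} to the moving frame. Averages of conditional expectations were used as cutoffs by Giunti, C.~Gu and Mourrat \cite{GGM2}. Chaos expansions and homogenization are combined, in a different way, in \cite{GY}. The two marginals of the joint limit in Lemma~\ref{l.clt} are classical \cite{F,KV,S}. Apart from textbook facts, the only result that we use without proof is Varadhan's decomposition of closed forms, stated in the appendix.

\subsection{Notation and main result}
We write $|x|$ for the supremum norm, $\Lambda_R=\{x\in\Z^d:|x|\le R\}$, $\Z^d_*=\Z^d\setminus\{0\}$ and $b_i=\{0,e_i\}$. We set $(\tau_x\eta)(y)=\eta(x+y)$ and $\tau_xF=F\circ\tau_x$. For any pair of sites $b=\{x,y\}$, we set $\nabla_bF(\eta)=F(\eta^b)-F(\eta)$. A function is \emph{local} if it depends on finitely many sites, and \emph{$R$-local} if it depends only on the sites in $\Lambda_R$.

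We assume that $c_b\ge1$ is local, that $c_{x+b}=\tau_xc_b$, and that $c_b$ does not depend on the values of $\eta$ at the endpoints of $b$. Let $\Sigma_b$ be the union of $b$ and the set of sites on which $c_b$ depends. We fix an integer $\ell\ge2$ that bounds the diameters of the sets $\Sigma_b$. We also fix $\rho\in(0,1)$, let $\mu$ be the Bernoulli product measure of density $\rho$, and set
\[
\xi_x=\frac{\eta(x)-\rho}{\sqrt{\rho(1-\rho)}}.
\]
Constants $c,C$ may always depend on $d$, $\rho$ and the rates.

Let $X_t$ be the position of the particle that starts at the origin, and let $\zeta_t=\tau_{X_t}\eta_t$. This is a Markov process on $\Omega=\{\zeta:\zeta(0)=1\}$. For a neighbor $z$ of the origin, set
\[
\theta_z\zeta=\tau_z(\zeta^{\{0,z\}}),\qquad \nabla_zf=f\circ\theta_z-f,\qquad c_z(\zeta)=(1-\zeta(z))\,c_{\{0,z\}}(\zeta).
\]
The generator of $(\zeta_t)$ is
\[
L=\sum_{b\not\ni0}c_b\nabla_b+\sum_{z\sim0}c_z\nabla_z,
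\]
and $P_t=e^{tL}$. Let $\nu=\mu(\,\cdot\mid\eta(0)=1)$. We write $\la\cdot\ra$ and $\la\cdot\ra_\mu$ for the expectations under $\nu$ and $\mu$, and $\|\cdot\|_p$ for the norm of $L^p(\nu)$, with $\|\cdot\|=\|\cdot\|_2$. The map $\theta_z$ preserves $\nu$, has inverse $\theta_{-z}$, and satisfies $c_{-z}\circ\theta_z=c_z$. Hence $\nu$ is reversible, with Dirichlet form
\[
\cE(u,v)=\frac12\sum_{b\not\ni0}\la c_b\nabla_bu\,\nabla_bv\ra+\frac12\sum_{z\sim0}\la c_z\nabla_zu\,\nabla_zv\ra,\qquad\cE(u)=\cE(u,u).
\]
Local functions are a core for $L$ in $L^2(\nu)$. Indeed, they are a core for the first sum in $L$ by \cite[Theorem~I.3.9 and Proposition~IV.4.1]{Lig}, and the second sum is a bounded operator. By the spectral theorem,
\begin{equation}\label{e.energy}
\cE(P_tg)\le\|g\|^2/(2t).
\end{equation}
Since $\Z^d_*$ is connected, a function of zero energy is exchangeable, hence constant. So $\nu$ is ergodic.

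Two matrices enter the result. For $q\in\R^d$ and $F$ local, define elements $\omega^q$ and $dF$ of $L^2(\mu)^d$, and a scalar product on this space, by
\[
\omega^q_i=q_i(\xi_0-\xi_{e_i}),\qquad(dF)_i=\sum_x\nabla_{b_i}\tau_xF,\qquad[\omega,\omega']=\frac12\sum_{i=1}^d\la c_{b_i}\omega_i\omega'_i\ra_\mu.
\]
Set also
\[
\cQ_q(F)=\frac12\sum_{b\not\ni0}\la c_b(\nabla_bF)^2\ra+\frac12\sum_{z\sim0}\la c_z(q\cdot z+\nabla_zF)^2\ra.
\]
The \emph{bulk diffusion matrix} $\bD$ and the \emph{self-diffusion matrix} $\bS$ are the symmetric matrices given by
\[
q\cdot\bD q=\inf_{F\text{ local}}[\omega^q+dF,\omega^q+dF],\qquad q\cdot\bS q=\inf_{F\text{ local}}\cQ_q(F).
\]
We have $\bS\ge0$. We also have $\bD\ge\mathrm{Id}$, because $c_b\ge1$ and
\begin{equation}\label{e.orth}
\la(dF)_i(\xi_0-\xi_{e_i})\ra_\mu=2\sum_x\la\tau_xF\,(\xi_{e_i}-\xi_0)\ra_\mu=0.
\end{equation}
Let $G_t$ be the heat kernel of $\nabla\cdot(\bD+\bS)\nabla$ on $\R^d$, that is, the centered Gaussian density with covariance $2t(\bD+\bS)$. For a local function $f$ on $\Omega$, we denote by $\bar f(\rho)=\la f\ra$ its mean as a function of the density. This is a polynomial.

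\begin{thm}\label{t.main}
Let $d\ge2$ and $p\in[2,\infty)$.
\begin{itemize}
\item[(a)] There is $C(p)<\infty$ such that for every $R\ge1$, every $R$-local $f$ and every $t\ge0$,
\[
\|P_tf-\la f\ra\|_p\le C\Bigl(1+\frac t{R^2}\Bigr)^{-\frac d4}\|f\|_p.
\]
\item[(b)] For every $\eps>0$ there is $C(p,\eps)<\infty$ such that if moreover $\bar f'(\rho)=0$, then
\[
\|P_tf-\la f\ra\|_p\le C\Bigl(1+\frac t{R^2}\Bigr)^{-\frac d4-\frac12+\eps}\|f\|_p.
\]
\item[(c)] For every local $f$,
\[
\lim_{t\to\infty}t^{\frac d4}\,\Bigl\|P_tf-\la f\ra-\bar f'(\rho)\sum_{x\ne0}G_t(x)\bigl(\zeta(x)-\rho\bigr)\Bigr\|_p=0.
\]
\end{itemize}
\end{thm}

\subsection{Consequences of the main result}
The first consequence describes the fluctuations of $P_tf$ and its almost sure decay.

\begin{cor}\label{c.fluct}
Let $f$ be local.
\begin{itemize}
\item[(i)] Under $\nu$, the variable $t^{d/4}(P_tf-\la f\ra)$ converges in law, with all its moments, to a centered Gaussian of variance
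\[
\frac{\rho(1-\rho)\,\bar f'(\rho)^2}{\sqrt{(8\pi)^d\det(\bD+\bS)}}.
\]
\item[(ii)] For every $\eps>0$ and $\nu$-almost every $\zeta$, we have $P_tf(\zeta)-\la f\ra=O(t^{-d/4+\eps})$.
\end{itemize}
\end{cor}

The second concerns the motion of the particle. Its drift in the direction $q\in\R^d$ is $j_q=\sum_{z\sim0}(q\cdot z)c_z$.

\begin{cor}\label{c.corr}
Let $q\in\R^d$.
\begin{itemize}
\item[(i)] If $d\ge3$, the equation $-L\chi_q=j_q$ has a solution that belongs to $L^p(\nu)$ for every $p<\infty$. In equilibrium, $q\cdot X_t+\chi_q(\zeta_t)$ is a martingale.
\item[(ii)] For $d\ge2$ and $\eps>0$ there is $C(q,\eps)<\infty$ such that for every $R\ge1$,
\[
0\le\inf_{F\ R\text{-local}}\cQ_q(F)-q\cdot\bS q\le CR^{-d+\eps}.
\]
\end{itemize}
\end{cor}

Part (i) is the counterpart of \cite[Corollary~1.2]{GM}. For simple exclusion, the convergence of finite-dimensional approximations of $\bS$ was studied in \cite{LOV}, without a rate. See \cite{DES} for their numerical use.

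\subsection{On the optimality of the exponents}
By Corollary~\ref{c.fluct}, the exponent $d/4$ is attained whenever $\bar f'(\rho)\ne0$, for instance by $f(\zeta)=\zeta(e_1)$. To test the dependence on $R$, take $\varphi\in C_c^\infty((-1,1)^d)$ and $f_R=R^{-d/2}\sum_{x\ne0}\varphi(x/R)\xi_x$. Proposition~\ref{p.hom} below gives
\[
\lim_{R\to\infty}\|P_{sR^2}f_R\|=\|G_s*\varphi\|_{L^2(\R^d)}.
\]
For large $s$, this is of order $s^{-d/4}$ if $\int\varphi\ne0$. If $\varphi$ is odd and $\int x_1\varphi\neq0$, it is of order $s^{-d/4-1/2}$, and $\bar f_R'(\rho)=0$. So (a) is sharp, and (b) is sharp up to $\eps$. We do not remove this $\eps$, which also appears in \cite{GM}. Since we argue by compactness, our constants are not explicit.

\subsection{Organisation of the paper}
Section~\ref{s.loc} contains the a priori bounds, and Section~\ref{s.hom} identifies the scaling limit of $P_t$. Theorem~\ref{t.main} and its corollaries are proved in Section~\ref{s.main}. The appendix contains the proof of a homogenization lemma in the fixed frame.

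\section{Localization and compactness bounds}\label{s.loc}

The products $\xi_B=\prod_{x\in B}\xi_x$, indexed by the finite sets $B\subset\Z^d_*$, form an orthonormal basis of $L^2(\nu)$. We write $\hat v(B)=\la v\,\xi_B\ra$, and define the degree operator by $N\xi_B=(\#B)\,\xi_B$. For $\Lambda\subset\Z^d$, let $A_\Lambda$ be the conditional expectation given the sites in $\Lambda$. It is the projection on the span of the $\xi_B$ with $B\subset\Lambda$. We write $A_R=A_{\Lambda_R}$. In this section, all edges are edges of $\Z^d_*$.

We prove three lemmas. The first says that the dependence of $P_tf$ on the configuration spreads diffusively. The second says that the energy controls the degree.

\begin{lem}\label{l.loc}
There is $C<\infty$ such that for $p\in[2,\infty)$, $s\ge1$, $0\le t\le s^2$ and $0\le R\le R'$,
\[
\|(1-A_{R'})P_tA_R\|_{L^p\to L^p}\le C\exp\Bigl(-\frac{R'-R}{ps}\Bigr).
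\]
\end{lem}

\begin{lem}\label{l.deg}
For $R\ge1$ and $v$ in the domain of $\cE$,
\[
\la A_Rv\;NA_Rv\ra\le C\bigl(R^2\cE(v)+\|v\|^2\bigr).
\]
\end{lem}

The third is a version of Rellich's theorem. Let $\cF=\bigoplus_{m\ge0}L^2_{\rm sym}((\R^d)^m)$ be the Fock space, whose elements we write as $U=(U^{(m)})_{m\ge0}$. For $r\ge1$, define an isometry $J_r:L^2(\nu)\to\cF$ by $(J_rv)^{(0)}=\la v\ra$ and
\[
(J_rv)^{(m)}(x_1,\dots,x_m)=\frac{r^{md/2}}{\sqrt{m!}}\;\hat v\bigl(\{\lfloor rx_1\rfloor,\dots,\lfloor rx_m\rfloor\}\bigr)
\]
if the sites $\lfloor rx_i\rfloor$ are distinct and non-zero. Otherwise the value is $0$.

\begin{lem}\label{l.comp}
Let $r_n\to\infty$ and let $(v_n)$ be a sequence in the domain of $\cE$ such that
\[
\sup_n\bigl(\|v_n\|^2+r_n^2\cE(v_n)\bigr)<\infty,\qquad\lim_{K\to\infty}\sup_n\|(1-A_{Kr_n})v_n\|=0.
\]
Then $(J_{r_n}v_n)$ is relatively compact in $\cF$.
\end{lem}

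\begin{proof}[Proof of Lemma~\ref{l.loc}]
For $u$ in the domain of $\cE$ and an integer $k\ge\ell$, define the local energy
\[
E_k=\frac12\sum_{b:\,\Sigma_b\subset\Lambda_k}\la c_b(A_k\nabla_bu)^2\ra+\frac12\sum_{z\sim0}\la c_z(A_k\nabla_zu)^2\ra.
\]
If $c\ge0$ is $k$-local and $k'\ge k$, then
\begin{equation}\label{e.pyth}
\la c\,(A_{k'}h)^2\ra-\la c\,(A_kh)^2\ra=\la c\,((A_{k'}-A_k)h)^2\ra.
\end{equation}
So each term of $E_k$ is non-decreasing in $k$, and $E_k\le\cE(u)$.

\emph{Step 1.} We show that for $k\ge2\ell$,
\begin{equation}\label{e.cacc}
\cE(u,A_ku)\ge E_k-C\,(E_{k+\ell}-E_{k-\ell})^{1/2}\,\|(A_{k+\ell}-A_{k-\ell})u\|.
\end{equation}
An edge with $\Sigma_b\subset\Lambda_k$ satisfies $\nabla_bA_k=A_k\nabla_b$, and contributes to $\cE(u,A_ku)$ exactly its term in $E_k$. An edge disjoint from $\Lambda_k$ contributes nothing. For any other edge, $\Sigma_b$ is contained in $\Lambda_{k+\ell}$ but not in $\Lambda_k$. Write $A_k=A^b-Q_b$ with $A^b=A_{\Lambda_k\cup\Sigma_b}$. Since $A^b$ commutes with $\nabla_b$ and with multiplication by $c_b$,
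\begin{align*}
\la c_b\nabla_bu\,\nabla_bA_ku\ra&=\la c_b(A^b\nabla_bu)^2\ra-\la c_b(A_{k+\ell}\nabla_bu)\,\nabla_bQ_bu\ra\\
&\ge-C\la c_b(A_{k+\ell}\nabla_bu)^2\ra^{1/2}\,\|Q_bu\|.
\end{align*}
The sum of $\la c_b(A_{k+\ell}\nabla_bu)^2\ra$ over these edges is at most $2(E_{k+\ell}-E_k)$. The operator $Q_b$ projects on the $\xi_B$ with $\emptyset\ne B\setminus\Lambda_k\subset\Sigma_b$, and a given set $B$ has this property for at most $C$ edges. Thus $\sum_b\|Q_bu\|^2\le C\|(A_{k+\ell}-A_k)u\|^2$. By the Cauchy--Schwarz inequality, these edges are accounted for by the error term in \eqref{e.cacc}.

We turn to the jumps of the tagged particle. We have $\xi_x\circ\theta_z=\xi_{\pi(x)}$, where $\pi(x)=x+z$ for $x\ne-z$, and $\pi(-z)=z$. This permutation of $\Z^d_*$ changes $|x|$ by at most one. With $A'=A_{\pi(\Lambda_k\setminus\{0\})}$, we get
\[
\nabla_zA_ku=A_k\nabla_zu+(A'-A_k)(u\circ\theta_z).
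\]
The first term yields the term of $E_k$ indexed by $z$. For the second, let $\Pi=A_{k+1}-A_{k-1}$. Then $A'-A_k=\Pi(A'-A_k)\Pi$, the projection $\Pi$ commutes with multiplication by $c_z$, and $\|\Pi(u\circ\theta_z)\|\le\|(A_{k+2}-A_{k-2})u\|$. Hence
\[
\bigl|\la c_z\nabla_zu\;(A'-A_k)(u\circ\theta_z)\ra\bigr|\le C\la c_z(\Pi\nabla_zu)^2\ra^{1/2}\,\|(A_{k+2}-A_{k-2})u\|.
\]
By \eqref{e.pyth}, $\la c_z(\Pi\nabla_zu)^2\ra\le2(E_{k+1}-E_{k-1})$. As $\ell\ge2$, this proves \eqref{e.cacc}.

\emph{Step 2.} At the cost of changing $C$, we may assume that $R$ and $R'$ are integers and that $R\ge2\ell$. Let $a_k=e^{-(k-R)/s}$. For any bounded non-negative sequence $(y_k)$,
\begin{equation}\label{e.sbp}
\sum_{k\ge R}a_k(y_{k+\ell}-y_{k-\ell})\le\sum_{k\ge R+\ell}(a_{k-\ell}-a_{k+\ell})\,y_k\le\frac Cs\sum_{k\ge R}a_ky_k.
\end{equation}
Let $u_t=P_tg$ and $\Phi(t)=\sum_{k\ge R}a_k\|A_ku_t\|^2$. We apply \eqref{e.cacc}, the Cauchy--Schwarz inequality, and \eqref{e.sbp} for $y_k=E_k$ and for $y_k=\|A_ku_t\|^2$. For $t>0$, this gives
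\begin{align*}
\Phi'(t)&=-2\sum_{k\ge R}a_k\,\cE(u_t,A_ku_t)\\
&\le-2\sum_{k\ge R}a_kE_k+\frac Cs\Bigl(\sum_{k\ge R}a_kE_k\Bigr)^{1/2}\Phi(t)^{1/2}\le\frac C{s^2}\,\Phi(t).
\end{align*}
So $\Phi(t)\le C\Phi(0)$ for $t\le s^2$. We always have $\Phi(t)\ge\|A_Ru_t\|^2\sum_{k\ge R}a_k$. If $A_{R'}g=0$, we also have $\Phi(0)\le a_{R'}\|g\|^2\sum_{k\ge R}a_k$. Therefore
\[
\|A_RP_t(1-A_{R'})\|_{L^2\to L^2}\le Ce^{-(R'-R)/(2s)}.
\]
Taking the adjoint proves the lemma for $p=2$. The norm on $L^\infty$ is at most $2$, and the Riesz--Thorin theorem gives the general case.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.deg}]
We may assume that $R$ is an integer. Let $w=R^{-1}\sum_{k=R}^{2R-1}A_kv$. This function is $2R$-local and $A_Rw=A_Rv$, so it is enough to bound $\la w\,Nw\ra$.

Let $h(x)^2=\sum_{B\ni x}\hat w(B)^2$ with $h\ge0$, so that $\la w\,Nw\ra=\sum_{x\neq0}h(x)^2$. For an edge $b=\{x,y\}$, the transposition of $x$ and $y$ maps the sets containing $x$ onto the sets containing $y$. The triangle inequality thus gives $|h(x)-h(y)|\le\|\nabla_bw\|$. The function $h$ vanishes outside $\Lambda_{2R}$, and $\Z^d_*$ is a disjoint union of half-lines parallel to $e_1$. The Poincar\'e inequality on each of them yields
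\[
\la w\,Nw\ra\le CR^2\sum_b\|\nabla_bw\|^2.
\]

Let $b=\{x,y\}$ with $|x|\le|y|$. The operator $\nabla_b$ commutes with $A_k$ unless $|x|=k<|y|$. In that case $A_k=A_{\Lambda_k\cup\{y\}}-Q_y$, where the first term commutes with $\nabla_b$, and $Q_y$ projects on the $\xi_B$ such that $y$ is the only point of $B$ of maximal norm. Hence
\[
\|\nabla_bw\|\le\|\nabla_bv\|+\frac2R\,\|Q_yv\|.
\]
The projections $Q_y$ are mutually orthogonal. So $\sum_b\|\nabla_bw\|^2\le C\cE(v)+CR^{-2}\|v\|^2$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.comp}]
We omit the index $n$. By Lemma~\ref{l.deg}, the components of $A_{Kr}v$ of degree larger than $m$ have total squared norm at most $CK^2/m$. By the second hypothesis, it is therefore enough to show that for each fixed $m\ge1$, the functions $(J_rv)^{(m)}$ are relatively compact in $L^2_{\rm loc}$.

Define $V$ on $(\Z^d)^m$ by $V(x_1,\dots,x_m)=\hat v(\{x_1,\dots,x_m\})$ if the $x_i$ are distinct and non-zero, and $V=0$ otherwise. Fix $\delta>0$ and partition $\Z^d$ into cubes of side $M=\lceil\delta r\rceil$. Let $\Pi_i$ be the operator that averages the $i$-th variable over these cubes. Then
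\[
\|V-\Pi_1V\|_{\ell^2}^2=\frac1{2M^d}\sum_{x,y}\ \sum_{x_2,\dots,x_m}\bigl(V(x,x_2,\dots,x_m)-V(y,x_2,\dots,x_m)\bigr)^2,
\]
where $x$ and $y$ lie in the same cube. If $x$ or $y$ belongs to $\{0,x_2,\dots,x_m\}$, one of the two values of $V$ is zero. These terms add up to at most $2m\|V\|_{\ell^2}^2$. For given $x$ and $y$, the other terms add up to at most $m!\,\|\nabla_{\{x,y\}}v\|^2$.

Join $x$ to $y$ by the path that adjusts one coordinate after another. If it meets the origin, insert a detour of at most four steps, which is possible since $d\ge2$, and erase any loop. These paths have length at most $CM$, and each edge lies on at most $CM^{d+1}$ of them. The transposition of $x$ and $y$ is a product of exchanges along the path, in which each edge is used at most twice. Since exchanges preserve $\nu$, the norm $\|\nabla_{\{x,y\}}v\|$ is at most twice the sum of $\|\nabla_bv\|$ along the path. We obtain
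\[
\|V-\Pi_1V\|^2_{\ell^2}\le C(m)\bigl(M^2\cE(v)+M^{-d}\|v\|^2\bigr).
\]

By symmetry, $\|V-\Pi_1\cdots\Pi_mV\|_{\ell^2}\le m\|V-\Pi_1V\|_{\ell^2}$. For large $n$, the function $(J_rv)^{(m)}$ is thus within $C(m)\delta$ in $L^2$ of a step function on a grid of mesh $M/r\in[\delta,2\delta]$. For fixed $\delta$, these step functions are bounded in $L^\infty$ and locally in $BV$, so they are relatively compact in $L^2_{\rm loc}$. As $\delta$ is arbitrary, the proof is complete.
\end{proof}

\section{Homogenization in the frame of the particle}\label{s.hom}

Let $\bar P_t$ be the semigroup on $\cF$ that fixes $U^{(0)}$ and acts on $U^{(m)}$ as the Fourier multiplier
\begin{equation}\label{e.mult}
\exp\Bigl(-t\sum_{i=1}^mk_i\cdot\bD k_i-t\,\Bigl(\sum_{i=1}^mk_i\Bigr)\cdot\bS\Bigl(\sum_{i=1}^mk_i\Bigr)\Bigr).
\end{equation}
It describes an Ornstein--Uhlenbeck field observed from an independent Brownian motion. This section shows that it is the scaling limit of $P_t$.

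\begin{prop}\label{p.hom}
Let $r_n\to\infty$ and $t\ge0$. If $J_{r_n}v_n\to U$ in $\cF$, then $J_{r_n}P_{r_n^2t}\,v_n\to\bar P_tU$ in $\cF$.
\end{prop}

Let $\cS$ be the space of real Schwartz functions on $\R^d$, and let $(\cdot,\cdot)$ be the scalar product of $L^2(\R^d)$. For $\psi\in\cS$, set
\[
Y_r(\psi)=r^{-d/2}\sum_{x\in\Z^d}\psi(x/r)\,\xi_x,\qquad\psi_s=e^{s\Delta_\bD}\psi,\qquad\text{where }\Delta_\bD=\nabla\cdot\bD\nabla.
\]
Let $\E$ be the expectation for the process started from $\nu$. The proposition will follow from a joint central limit theorem for the density field and the particle.

\begin{lem}\label{l.clt}
For $\varphi,\psi\in\cS$, $q\in\R^d$ and $t>0$,
\begin{multline*}
\lim_{r\to\infty}\E\exp\Bigl(iY_r(\varphi)(\eta_0)+iY_r(\psi)(\eta_{r^2t})+\frac ir\,q\cdot X_{r^2t}\Bigr)\\
=\exp\Bigl(-\tfrac12(\varphi,\varphi)-\tfrac12(\psi,\psi)-(\varphi,\psi_t)-t\,q\cdot\bS q\Bigr).
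\end{multline*}
\end{lem}

Its proof uses a statement about the fixed frame, which is proved in the appendix. Let $\sigma^q$ be the projection of $\omega^q$ on the orthogonal complement of $\{dF:F\text{ local}\}$ for the scalar product $[\cdot,\cdot]$. Then
\begin{equation}\label{e.sigma}
[\sigma^q,\sigma^{q'}]=[\sigma^q,\omega^{q'}]=q\cdot\bD q'.
\end{equation}
Let $\cE^\circ(u,v)=\frac12\sum_b\la c_b\nabla_bu\nabla_bv\ra_\mu$ be the Dirichlet form of $L^\circ$.

\begin{lem}\label{l.bulk}
Let $\psi\in\cS$, $s>0$ and $v_{r,s}=e^{r^2sL^\circ}Y_r(\psi)$. As $r\to\infty$, we have $v_{r,s}-Y_r(\psi_s)\to0$ in $L^2(\mu)$, and
\begin{equation}\label{e.twoscale}
\sum_{x,i}\Bigl\la\Bigl(r\nabla_{x+b_i}v_{r,s}-r^{-d/2}\sum_{j=1}^d\partial_j\psi_s(x/r)\,\tau_x\sigma^{e_j}_i\Bigr)^2\Bigr\ra_\mu\to0.
\end{equation}
\end{lem}

We also recall two identities for the drift. Since $\la c_z\,g\circ\theta_z\ra=\la c_{-z}\,g\ra$, we have
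\begin{equation}\label{e.drift}
\la j_q\,g\ra=-\frac12\sum_{z\sim0}(q\cdot z)\la c_z\nabla_zg\ra.
\end{equation}
Let $\|h\|_{-1}^2=\sup_{g\text{ local}}(2\la hg\ra-\cE(g))=\int_0^\infty\la h\,P_sh\ra\,ds$. For local $F$ and $g$, \eqref{e.drift} gives $\cQ_q(F+g)=\cQ_q(F)-2\la(j_q+LF)g\ra+\cE(g)$. Minimizing over $g$, we get
\begin{equation}\label{e.gap}
\cQ_q(F)-q\cdot\bS q=\|j_q+LF\|_{-1}^2.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{l.clt}]
Let $T=r^2t$ and $\eps\in(0,1)$. In this proof, constants may depend on $\psi$, $q$ and $t$. Let $\mathcal N_b$ count the exchanges across $b$, including those that do not change the configuration. Its intensity at time $u$ is $c_b(\eta_u)$. For a predictable family $g=(g_b(u))$, let
\[
M_T(g)=\sum_b\int_0^Tg_b(u)\bigl(d\mathcal N_b(u)-c_b(\eta_u)\,du\bigr).
\]
This martingale has bracket $\int_0^T\sum_bc_bg_b^2\,du$. We will use that $\nu\le\rho^{-1}\mu$ to transfer estimates from the stationary process in the fixed frame.

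\emph{Step 1: the field.} The function $Y_r(\psi)$ has summable single-site oscillations, and this property is preserved by $e^{uL^\circ}$ \cite[Theorem~I.3.9]{Lig}. It\^o's formula thus gives
\[
Y_r(\psi)(\eta_T)=v_{r,t}(\eta_0)+M_T(g^0),\qquad g^0_b(u)=\nabla_bv_{r,\,t-u/r^2}(\eta_{u-}).
\]
Choose local functions $\tilde\sigma^j_i$ within $\eps$ of $\sigma^{e_j}_i$ in $L^2(\mu)$, and set
\[
g_{x+b_i}(u)=r^{-1-d/2}\sum_j\partial_j\psi_{t-u/r^2}(x/r)\,\tau_x\tilde\sigma_i^j(\eta_{u-}).
\]
Since $r^2\cE^\circ(v_{r,s})\le r^2\cE^\circ(Y_r(\psi))\le C$, we can integrate \eqref{e.twoscale} over $s\in(0,t)$ by dominated convergence. Lemma~\ref{l.bulk} then yields
\begin{equation}\label{e.app1}
\limsup_{r\to\infty}\E\bigl|Y_r(\psi)(\eta_T)-Y_r(\psi_t)(\eta_0)-M_T(g)\bigr|^2\le C\eps^2.
\end{equation}
At each time, $r^2\sum_bc_bg_b^2$ is a weighted spatial average of local functions. For fixed $\eps$, it is bounded and its variance under $\mu$ is $O(r^{-d})$. By \eqref{e.sigma}, the bracket of $M_T(g)$ therefore converges in probability to a constant, equal to
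\[
2\int_0^t(\nabla\psi_s,\bD\nabla\psi_s)\,ds+O(\eps)=(\psi,\psi)-(\psi_t,\psi_t)+O(\eps).
\]

\emph{Step 2: the particle.} Choose a local $F$ with $\cQ_q(F)\le q\cdot\bS q+\eps^2$. Let $r\,g'_b(u)$ be the change of $q\cdot X+F(\zeta)$ that an exchange across $b$ at time $u$ would cause. Then
\[
q\cdot X_T+F(\zeta_T)-F(\zeta_0)=rM_T(g')+\int_0^T(j_q+LF)(\zeta_u)\,du.
\]
By stationarity and \eqref{e.gap}, the second moment of the integral is at most $2T\|j_q+LF\|_{-1}^2\le2T\eps^2$. Hence
\begin{equation}\label{e.app2}
\limsup_{r\to\infty}\E\bigl|r^{-1}q\cdot X_T-M_T(g')\bigr|^2\le C\eps^2.
\end{equation}
The bracket of $M_T(g')$ is $r^{-2}\int_0^T\Gamma(\zeta_u)\,du$, where $\Gamma$ is a local function of mean $2\cQ_q(F)$. By ergodicity, it converges in probability to $2t\,\cQ_q(F)$.

\emph{Step 3: conclusion.} Fix $\eps$. At each time, $g'_b$ is $O(1/r)$ and vanishes for all but a bounded number of edges. Thus $\int_0^T\sum_bc_b|g_bg'_b|\,du=O(r^{-d/2})$. The martingale $H=M(g+g')$ has jumps of size $O(1/r)$. Its bracket $\beta_T$ is bounded and converges in probability to a constant
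\[
a_\eps=(\psi,\psi)-(\psi_t,\psi_t)+2t\,q\cdot\bS q+O(\eps).
\]
Since $e^{ih}-1-ih+h^2/2=O(|h|^3)$, It\^o's formula gives
\[
\E\bigl[\exp(iH_T+\beta_T/2)\mid\eta_0\bigr]=1+O(1/r).
\]
So $\E[e^{iH_T}\mid\eta_0]\to e^{-a_\eps/2}$ in $L^1$. Moreover, $Y_r(\varphi+\psi_t)(\eta_0)$ is asymptotically Gaussian with variance $(\varphi+\psi_t,\varphi+\psi_t)$. We combine these two facts with \eqref{e.app1} and \eqref{e.app2}, and let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.hom}]
We take $t>0$ and work in the complexified spaces. For real $\varphi\in C_c^\infty(\R^d)$, set
\[
\mathbf e_r(\varphi)=\prod_{x\ne0}\bigl(1+ir^{-d/2}\varphi(x/r)\xi_x\bigr),\qquad\mathbf e(\varphi)=\Bigl(\frac{(i\varphi)^{\otimes m}}{\sqrt{m!}}\Bigr)_{m\ge0}.
\]
Each component of $J_r\mathbf e_r(\varphi)$ converges to that of $\mathbf e(\varphi)$, and the $m$-th one has squared norm at most $C^m/m!$. Thus $J_r\mathbf e_r(\varphi)\to\mathbf e(\varphi)$. The vectors $\mathbf e(\varphi)$ span a dense subspace of $\cF$. The functions $\mathbf e_r(\varphi)$ are uniformly bounded, and expanding the logarithm shows that
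\begin{equation}\label{e.exp}
\mathbf e_r(\varphi)-\exp\bigl(iY_r(\varphi)+\tfrac12(\varphi,\varphi)\bigr)\to0\quad\text{in }L^2(\nu).
\end{equation}

Let $\varphi,\psi\in C_c^\infty(\R^d)$ and $T=r^2t$. We have $Y_r(\psi)(\zeta_T)=\mathcal Y_r(X_T/r)$, where
\[
\mathcal Y_r(y)=Y_r\bigl(\psi(\cdot-y)\bigr)(\eta_T).
\]
Each derivative of $\mathcal Y_r$ has a second moment bounded uniformly in $y$ and $r$. By the Sobolev embedding, $(\mathcal Y_r)$ is tight for locally uniform convergence. Lemma~\ref{l.clt}, applied to linear combinations of translates of $\psi$, identifies the limit in law of $(Y_r(\varphi)(\eta_0),\mathcal Y_r,X_T/r)$. It is centered Gaussian, and its last component $Z$ has covariance $2t\bS$ and is independent of the other two. Evaluation of a function at a point is jointly continuous, so \eqref{e.exp} gives
\[
\lim_{r\to\infty}\bigl\la\overline{\mathbf e_r(\varphi)}\;P_T\mathbf e_r(\psi)\bigr\ra=\mathbb E\exp\bigl((\varphi,\psi_t(\cdot-Z))\bigr)=\bigl(\mathbf e(\varphi),\bar P_t\mathbf e(\psi)\bigr)_\cF.
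\]
The last equality holds because $\bar P_t\mathbf e(\psi)=\mathbb E\,\mathbf e(\psi_t(\cdot-Z))$, by \eqref{e.mult}.

It follows that the self-adjoint contractions $T_r(t)=J_rP_{r^2t}J_r^*$ converge weakly to $\bar P_t$ for every $t>0$. Since $T_r(t)^2=T_r(2t)$, we also have $\|T_r(t)U\|_\cF\to\|\bar P_tU\|_\cF$, so the convergence is strong. Finally, $J_rP_{r^2t}v=T_r(t)J_rv$.
\end{proof}

\section{Proof of Theorem \ref{t.main}}\label{s.main}

Define the \emph{mass} of $v$ by $\ms(v)=\sum_{x\ne0}\la v\,\xi_x\ra$, when the sum converges absolutely. For local $f$, differentiating the product measure in $\rho$ gives
\begin{equation}\label{e.mass}
\ms(f)=\sqrt{\rho(1-\rho)}\;\bar f'(\rho).
\end{equation}
The proof rests on two lemmas. The first shows that the mass is conserved, and bounds the tails of $P_tf$ in terms of its norms at earlier times.

\begin{lem}\label{l.tail}
Let $R\ge1$, let $f$ be $R$-local, and let $u_t=P_tf$.
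\begin{itemize}
\item[(i)] For every $t\ge0$, we have $\ms(u_t)=\ms(f)$.
\item[(ii)] Let $p\in[2,\infty)$, $\gamma\ge0$ and $\mathcal M_p(t)=\sup_{s\le t}(R^2+s)^\gamma\|u_s\|_p$. There are $c(p)>0$ and $C(p,\gamma)<\infty$ such that for $t\ge R^2$ and $K\ge2$,
\[
\|(1-A_{K\sqrt t})\,u_t\|_p\le Ce^{-cK}\,t^{-\gamma}\,\mathcal M_p(t).
\]
\end{itemize}
\end{lem}

\begin{proof}
(i) By Lemma~\ref{l.loc}, $\|(1-A_k)u_s\|$ decays exponentially in $k$, uniformly over $s\le t$. In particular, $\ms(u_t)$ is well defined. Let $k\ge\ell$ and $n_k=\sum_{0<|x|\le k+\ell}\xi_x$. For local $g$, the mean of $Lg$ vanishes at every density, so $\ms(Lg)=0$ by \eqref{e.mass}. Since $LA_ku_s$ is $(k+\ell)$-local, we get $\la Ln_k\;A_ku_s\ra=\ms(LA_ku_s)=0$. Hence
\[
\la n_ku_t\ra-\la n_kf\ra=\int_0^t\la Ln_k\;(1-A_k)u_s\ra\,ds.
\]
As $\|Ln_k\|\le Ck^d$, the right side tends to $0$ when $k\to\infty$.

(ii) Let $n\ge1$ be such that $4^{1-n}t\in[R^2,4R^2)$. Set $t_j=4^{-j}t$ for $0\le j<n$, and $t_n=0$. Set also
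\[
R_j=\tfrac12K\sqrt t\,\bigl(1+(2/3)^j\bigr),\qquad y_j=\|(1-A_{R_j})u_{t_j}\|_p.
\]
Then $R_0=K\sqrt t$, and $y_n=0$ because $R_n\ge R$. For $j<n$, we have
\[
R_j-R_{j+1}=\tfrac K6(4/3)^j\sqrt{t_j},\qquad R^2+t_{j+1}\ge4^{-j-1}t.
\]
Split $u_{t_{j+1}}$ into $A_{R_{j+1}}u_{t_{j+1}}$ and the remainder. Lemma~\ref{l.loc} with $s=\sqrt{t_j}$ gives
\[
y_j\le2y_{j+1}+C\exp\Bigl(-\frac K{6p}(4/3)^j\Bigr)\,4^{\gamma(j+1)}\,t^{-\gamma}\mathcal M_p(t).
\]
Multiplying by $2^j$ and summing over $j$ yields the claimed bound on $y_0$.
\end{proof}

The second lemma identifies the limit of any rescaled solution that does not grow too fast backwards in time.

\begin{lem}\label{l.blow}
Let $0\le\gamma<\frac d4+\frac12$. Let $f_n$ be centered and $R_n$-local with $R_n\ge1$, and let $r_n/R_n\to\infty$. Assume that
\begin{equation}\label{e.hyp}
\sup_n\ \sup_{s\le r_n^2}\Bigl(\frac{R_n^2+s}{r_n^2}\Bigr)^\gamma\|P_sf_n\|<\infty\qquad\text{and}\qquad r_n^{-d/2}\,\ms(f_n)\to\kappa.
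\end{equation}
Then $J_{r_n}P_{r_n^2}f_n$ converges in $\cF$ to $(0,\kappa G_1,0,0,\dots)$.
\end{lem}

\begin{proof}
It is enough to prove this along a subsequence of any given subsequence. For $s\in\{1,\frac12,\frac14,\dots\}$, let $w_{n,s}=P_{r_n^2s}f_n$. By \eqref{e.hyp}, \eqref{e.energy} and Lemma~\ref{l.tail}(ii), as soon as $r_n^2s\ge R_n^2$,
\begin{equation}\label{e.apriori}
\begin{gathered}
\|w_{n,s}\|\le Cs^{-\gamma},\qquad r_n^2\,\cE(w_{n,s})\le Cs^{-1-2\gamma},\\
\|(1-A_{Kr_n\sqrt s})\,w_{n,s}\|\le Ce^{-cK}s^{-\gamma}\quad\text{for all }K\ge0.
\end{gathered}
\end{equation}
The constants do not depend on $n$, $s$ or $K$. By Lemma~\ref{l.comp} and a diagonal argument, we may assume that $J_{r_n}w_{n,s}$ converges to some $U_s\in\cF$ for each $s$. We have $U_s^{(0)}=0$, and Proposition~\ref{p.hom} gives
\begin{equation}\label{e.flow}
U_1=\bar P_{1-s}U_s.
\end{equation}

By \eqref{e.apriori}, the $L^2$ norm of $U_s^{(m)}$ on $\{|x|>K\sqrt s\}\subset(\R^d)^m$ is at most $Ce^{-cK}s^{-\gamma}$. We apply the Cauchy--Schwarz inequality on the shells $\{K\sqrt s<|x|\le(K+1)\sqrt s\}$ and sum over the integers $K\ge0$. This gives
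\begin{equation}\label{e.L1}
\int|U_s^{(m)}|\le C(m)\,s^{\frac{md}4-\gamma},\qquad\int|x|\,|U_s^{(1)}(x)|\,dx\le Cs^{\frac d4+\frac12-\gamma}.
\end{equation}

Let $m\ge2$. Since $d\ge2$, we have $\frac{md}4\ge\frac d4+\frac12>\gamma$. By \eqref{e.flow} and \eqref{e.mult}, the Fourier transform of $U_1^{(m)}$ is bounded by $\int|U_s^{(m)}|$, which tends to $0$ with $s$. Thus $U_1^{(m)}=0$.

Let $m=1$. By Lemma~\ref{l.tail}(i), $\int(J_{r_n}w_{n,s})^{(1)}=r_n^{-d/2}\ms(f_n)$. The tail bound in \eqref{e.apriori} shows that these functions converge in $L^1$ as well as in $L^2$, so $\int U_s^{(1)}=\kappa$. By \eqref{e.flow} and \eqref{e.L1}, for every $k\in\R^d$,
\[
\Bigl|\int e^{-ik\cdot x}\,U_1^{(1)}(x)\,dx-\kappa\,e^{-(1-s)\,k\cdot(\bD+\bS)k}\Bigr|\le C|k|\,s^{\frac d4+\frac12-\gamma}.
\]
Letting $s\to0$ gives $U_1^{(1)}=\kappa G_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
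We may assume that $\la f\ra=0$, and we write $u_t=P_tf$. We treat (a) and (b) together. In case (a), let $\gamma=\frac d4$. In case (b), let $\gamma$ be any number in $[0,\frac d4+\frac12)$, and recall that $\ms(f)=0$ by \eqref{e.mass}. We must show that
\begin{equation}\label{e.goal}
(R^2+t)^\gamma\,\|u_t\|_p\le CR^{2\gamma}\,\|f\|_p.
\end{equation}

\emph{Step 1: the case $p=2$.} Suppose that \eqref{e.goal} fails. Then there are centered $R_n$-local functions $f_n$, of zero mass in case (b), and times $t_n$ such that
\[
\Theta_n=\Bigl(1+\frac{t_n}{R_n^2}\Bigr)^\gamma\,\frac{\|P_{t_n}f_n\|}{\|f_n\|}\to\infty.
\]
Decreasing $t_n$ if necessary, we may assume that $s\mapsto(R_n^2+s)^\gamma\|P_sf_n\|$ attains its maximum over $[0,t_n]$ at $t_n$. Let $r_n=\sqrt{t_n}$. Since $P_t$ is a contraction, $r_n/R_n\to\infty$.

Normalize $f_n$ so that $\|P_{t_n}f_n\|=1$. Then the first condition in \eqref{e.hyp} holds. The second holds with $\kappa=0$. This is clear in case (b). In case (a), the Cauchy--Schwarz inequality gives
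\[
r_n^{-d/2}\,|\ms(f_n)|\le C\,(R_n/r_n)^{d/2}\,\|f_n\|\le C/\Theta_n\to0.
\]
Lemma~\ref{l.blow} now gives $\|P_{t_n}f_n\|\to0$, a contradiction.

\emph{Step 2: a gain of integrability.} Let $p>2$. We claim that for every $K\ge2$ and $\alpha>0$ there is $C(p,K,\alpha)<\infty$ such that for all $t\ge1$ and $g\in L^p(\nu)$,
\begin{equation}\label{e.ehr}
\|A_{K\sqrt t}\,P_{t/2}\,g\|_p\le\alpha\|g\|_p+C\|g\|_2.
\end{equation}
Write $W=A_{K\sqrt t}P_{t/2}$, which is a contraction in every $L^p$. The operator $e^{-\delta N}$ is the Markov semigroup that resamples each site independently at rate one. By Lemma~\ref{l.deg} and \eqref{e.energy},
\[
\|(1-e^{-\delta N})Wg\|^2\le\delta\,\la Wg\;NWg\ra\le C\delta K^2\|g\|^2.
\]
The norm of $(1-e^{-\delta N})W$ on $L^\infty$ is at most $2$. By interpolation, we can fix $\delta=\delta(p,K,\alpha)>0$ such that its norm on $L^p$ is at most $\alpha/2$.

The Bernoulli law satisfies a logarithmic Sobolev inequality, and this inequality tensorizes. By Gross's theorem \cite{G} (see also \cite{DSC}), there is $c(\rho)>0$ such that $e^{-\delta N}$ is a contraction from $L^{p'}$ to $L^p$ whenever $p-1\le e^{c\delta}(p'-1)$. Choose such a $p'$ in $(2,p)$. By the H\"older and Young inequalities,
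\[
\|e^{-\delta N}Wg\|_p\le\|g\|_{p'}\le\frac\alpha2\|g\|_p+C\|g\|_2.
\]
This proves \eqref{e.ehr}.

\emph{Step 3: the case $p>2$.} For $t\ge R^2$, write
\[
u_t=(1-A_{K\sqrt t})\,u_t+A_{K\sqrt t}\,P_{t/2}\,u_{t/2}.
\]
Lemma~\ref{l.tail}(ii) and \eqref{e.ehr} give
\[
(R^2+t)^\gamma\|u_t\|_p\le C(p,\gamma)\bigl(e^{-cK}+\alpha\bigr)\mathcal M_p(t)+C(p,\gamma,K,\alpha)\,\mathcal M_2(t).
\]
Fix $K$ and $\alpha$ so that the coefficient of $\mathcal M_p(t)$ is at most $\frac12$. By Step~1, $\mathcal M_2(t)\le CR^{2\gamma}\|f\|_p$. For $t\le R^2$, the left side is at most $(2R^2)^\gamma\|f\|_p$. Therefore
\[
\mathcal M_p(t)\le\tfrac12\mathcal M_p(t)+CR^{2\gamma}\|f\|_p\quad\text{for all }t\ge0.
\]
Since $\mathcal M_p(t)$ is finite, \eqref{e.goal} follows. This proves (a) and (b).

\emph{Step 4: proof of (c).} Let $r_n\to\infty$. By (a), the functions $f_n=r_n^{d/2}f$ satisfy \eqref{e.hyp} with $\gamma=\frac d4$ and $\kappa=\ms(f)$. Hence $J_r(r^{d/2}u_{r^2})\to(0,\ms(f)G_1,0,\dots)$ as $r\to\infty$. Let
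\[
\lambda_t=\ms(f)\sum_{x\ne0}G_t(x)\,\xi_x=\bar f'(\rho)\sum_{x\ne0}G_t(x)(\zeta(x)-\rho).
\]
Since $G_{r^2}(x)=r^{-d}G_1(x/r)$, the vector $J_r(r^{d/2}\lambda_{r^2})$ has the same limit. As $J_r$ is an isometry, $t^{d/4}\|u_t-\lambda_t\|_2\to0$. By (a) and Hoeffding's inequality, $t^{d/4}\|u_t-\lambda_t\|_{2p}$ is bounded for $t\ge1$. H\"older's inequality then gives the convergence in $L^p$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.fluct}]
The variable $t^{d/4}\lambda_t$ is a sum of independent centered terms of size $O(t^{-d/4})$, and it is bounded in every $L^p$. Its variance tends to $\ms(f)^2\int G_1^2$, which is the stated value. Part (i) thus follows from the central limit theorem and Theorem~\ref{t.main}(c).

For (ii), note that $t\mapsto P_tf(\zeta)$ is Lipschitz with constant $\sup|Lf|$. It is therefore enough to consider a grid of mesh $n^{-d}$ in each interval $[n,n+1]$. By Theorem~\ref{t.main}(a), the probability that $|P_tf-\la f\ra|>n^{-d/4+\eps}$ at some point of this grid is at most $Cn^{d-\eps p}$. We take $p$ large and apply the Borel--Cantelli lemma.
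\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.corr}]
By \eqref{e.drift} with $g=1$, the function $j_q$ is centered at every density. So Theorem~\ref{t.main}(b) applies to it. Let $\chi^T=\int_0^TP_tj_q\,dt$, which satisfies $j_q+L\chi^T=P_Tj_q$.

If $d\ge3$, then $\frac d4+\frac12>1$, and $\chi^T$ converges in every $L^p$ to some $\chi_q$. Since $L$ is closed, $-L\chi_q=j_q$. The processes $q\cdot X_t-\int_0^tj_q(\zeta_s)\,ds$ and $\chi_q(\zeta_t)+\int_0^tj_q(\zeta_s)\,ds$ are martingales, which proves (i).

For (ii), let $\delta>0$ be small, let $R\ge\ell$ be an integer, and take $T=R^{2-\delta}$ and $F=A_R\chi^T$. By \eqref{e.gap},
\[
\bigl(\cQ_q(F)-q\cdot\bS q\bigr)^{1/2}\le\|P_Tj_q\|_{-1}+\cE(\chi^T-F)^{1/2}.
\]
Theorem~\ref{t.main}(b) gives
\[
\|P_Tj_q\|_{-1}^2=\int_0^\infty\|P_{T+s/2}\,j_q\|^2\,ds\le CT^{-\frac d2+\delta}.
\]
A $k$-local function $g$ satisfies $\cE(g)\le Ck^d\|g\|^2$. Hence, by Lemma~\ref{l.loc},
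\[
\cE(\chi^T-F)^{1/2}\le C\sum_{k\ge R}k^{d/2}\|(A_{k+1}-A_k)\chi^T\|\le CT\sum_{k\ge R}k^{d/2}e^{-k/(2\sqrt T)}.
\]
This decays faster than any power of $R$. Taking $\delta$ small enough completes the proof.
\end{proof}

\section{Appendix}

We extend $\omega\in L^2(\mu)^d$ to all edges by $\omega_{x+b_i}=\tau_x\omega_i$. Given edges $b^1,\dots,b^n$, let $\eta^{(j)}$ be obtained from $\eta$ by exchanging successively across $b^1,\dots,b^j$. We say that $\omega$ is \emph{closed} if, for every such sequence of edges,
\begin{equation}\label{e.closed}
\sum_{j=1}^n\omega_{b^j}(\eta^{(j-1)})=0\quad\mu\text{-almost surely on the event }\{\eta^{(n)}=\eta\}.
\end{equation}
Varadhan's decomposition was proved in this setting by Funaki, Uchiyama and Yau \cite[Theorem~4.1]{FUY}; see also \cite[Theorem~3]{BKS} and \cite{BS}.

\begin{thm}[\cite{FUY}]\label{t.var}
If $\omega\in L^2(\mu)^d$ is closed, then there is $q\in\R^d$ such that $\omega-\omega^q$ belongs to the closure of $\{dF:F\text{ local}\}$ in $L^2(\mu)^d$.
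\end{thm}

We deduce Lemma~\ref{l.bulk} from it by the usual method of two-scale convergence. Related quantitative statements can be found in \cite{GY}.

\begin{proof}[Proof of Lemma~\ref{l.bulk}]
\emph{Step 1.} Consider functions $v_r$, along a sequence $r\to\infty$, such that $v_r$ and $r^2L^\circ v_r$ are bounded in $L^2(\mu)$. In particular, $r^2\cE^\circ(v_r)$ is bounded. Assume that there is $\Psi\in L^2(\R^d)$ such that $\la v_rY_r(g)\ra_\mu\to(\Psi,g)$ for every $g\in\cS$. For $g\in\cS$, define $V_r=r^{1-d/2}\sum_xg(x/r)\tau_{-x}v_r$ and
\[
W_r(g)_i=\nabla_{b_i}V_r=r^{1-d/2}\sum_xg(x/r)\,\tau_{-x}\nabla_{x+b_i}v_r.
\]
We claim that
\begin{equation}\label{e.weak}
W_r(g)\rightharpoonup\sigma^q\text{ weakly in }L^2(\mu)^d,\qquad\text{where }q_i=-(\Psi,\partial_ig).
\end{equation}

By the Cauchy--Schwarz inequality, $W_r(g)$ is bounded. Let $\omega$ be a weak limit point. For fixed $y$, the difference $\nabla_{y+b_i}V_r-\tau_yW_r(g)_i$ equals
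\[
r^{1-d/2}\sum_x\bigl(g(x/r)-g((x+y)/r)\bigr)\,\tau_{-x}\nabla_{x+y+b_i}v_r,
\]
which is $O(1/r)$ in $L^2(\mu)$. Thus $\nabla_bV_r\rightharpoonup\omega_b$ along the subsequence, for every edge $b$. The family $(\nabla_bV_r)_b$ satisfies the relations \eqref{e.closed}, and they pass to weak limits. So $\omega$ is closed.

Let $q$ be given by Theorem~\ref{t.var}. By \eqref{e.orth},
\[
2q_i=\la\omega_i(\xi_0-\xi_{e_i})\ra_\mu=\lim2r^{1-d/2}\sum_xg(x/r)\la v_r(\xi_{x+e_i}-\xi_x)\ra_\mu=-2(\Psi,\partial_ig).
\]

Next, let $F$ be local and centered, and let $Z_r=r^{-d/2}\sum_xg(x/r)\tau_xF$. This function is bounded in $L^2(\mu)$. We have $\nabla_{x+b_i}Z_r=r^{-d/2}g(x/r)\tau_x(dF)_i$, up to errors whose squared norms add up to $O(r^{-2})$. Hence
\[
[W_r(g),dF]=r\,\cE^\circ(v_r,Z_r)+O(1/r)=-r^{-1}\la Z_r\;r^2L^\circ v_r\ra_\mu+O(1/r)\to0.
\]
So $\omega$ is orthogonal to every $dF$, and therefore $\omega=\sigma^q$. This proves \eqref{e.weak}.

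For $\varphi\in\cS$, we have $r\nabla_{x+b_j}Y_r(\varphi)=r^{-d/2}\partial_j\varphi(x/r)\,\tau_x(\xi_0-\xi_{e_j})$, up to errors of the same kind. By \eqref{e.weak} and \eqref{e.sigma},
\begin{equation}\label{e.flux}
r^2\cE^\circ(v_r,Y_r(\varphi))=\sum_j[W_r(\partial_j\varphi),\omega^{e_j}]+O(1/r)\to-(\Psi,\Delta_\bD\varphi).
\end{equation}

\emph{Step 2.} Let $h\in\cS$, $\lambda>0$ and $v_r=(\lambda-r^2L^\circ)^{-1}Y_r(h)$. The functions $x\mapsto r^{d/2}\la v_r\,\xi_{\lfloor rx\rfloor}\ra_\mu$ are bounded in $L^2(\R^d)$. Step~1 applies along any sequence on which they converge weakly, with $\Psi$ the limit. Testing the equation for $v_r$ against $Y_r(\varphi)$ and using \eqref{e.flux}, we get $(\Psi,\lambda\varphi-\Delta_\bD\varphi)=(h,\varphi)$. So $\Psi=(\lambda-\Delta_\bD)^{-1}h$, and
\[
\la Y_r(h)\,(\lambda-r^2L^\circ)^{-1}Y_r(h)\ra_\mu\to\bigl(h,(\lambda-\Delta_\bD)^{-1}h\bigr)\quad\text{for every }\lambda>0.
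\]
Since also $\la Y_r(h)^2\ra_\mu\to(h,h)$, the corresponding spectral measures converge weakly. By polarization,
\[
\la Y_r(h')\,\phi(-r^2L^\circ)Y_r(h)\ra_\mu\to\bigl(h',\phi(-\Delta_\bD)h\bigr)
\]
for all $h,h'\in\cS$ and every bounded continuous $\phi$ on $[0,\infty)$. The choices $\phi(x)=e^{-sx}$ and $\phi(x)=e^{-2sx}$ show that $v_{r,s}-Y_r(\psi_s)\to0$ in $L^2(\mu)$. The choice $\phi(x)=xe^{-2sx}$ shows that
\[
r^2\cE^\circ(v_{r,s})\to I:=(\nabla\psi_s,\bD\nabla\psi_s).
\]

\emph{Step 3.} By the spectral theorem, $r^2L^\circ v_{r,s}$ is bounded in $L^2(\mu)$ for fixed $s>0$. So Step~1 applies to $v_{r,s}$, with $\Psi=\psi_s$. Insert the weights $\frac12c_{x+b_i}\ge\frac12$ in the sum in \eqref{e.twoscale}, and expand the square. The result is
\[
r^2\cE^\circ(v_{r,s})-2\sum_j[W_r(\partial_j\psi_s),\sigma^{e_j}]+r^{-d}\sum_x(\nabla\psi_s\cdot\bD\nabla\psi_s)(x/r).
\]
By Step~2, \eqref{e.weak} and \eqref{e.sigma}, this converges to $I-2I+I=0$.
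\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} M.~Avellaneda and F.-H.~Lin. Compactness methods in the theory of homogenization. \emph{Comm. Pure Appl. Math.} 40 (1987), 803--847.

\bibitem{BKS} K.~Bannai, Y.~Kametani and M.~Sasada. Topological structures of large scale interacting systems via uniform functions and forms. arXiv:2009.04699.

\bibitem{BS} K.~Bannai and M.~Sasada. Varadhan's decomposition of shift-invariant closed $L^2$-forms for large scale interacting systems on the Euclidean lattice. arXiv:2111.08934.

\bibitem{BZ} L.~Bertini and B.~Zegarlinski. Coercive inequalities for Kawasaki dynamics. The product case. \emph{Markov Process. Related Fields} 5 (1999), 125--162.

\bibitem{CCR} N.~Cancrini, F.~Cesi and C.~Roberto. Diffusive long-time behavior of Kawasaki dynamics. \emph{Electron. J. Probab.} 10 (2005), 216--249.

\bibitem{DES} J.~Dabaghi, V.~Ehrlacher and C.~Str\"ossner. Tensor approximation of the self-diffusion matrix of tagged particle processes. arXiv:2204.03943.

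\bibitem{DSC} P.~Diaconis and L.~Saloff-Coste. Logarithmic Sobolev inequalities for finite Markov chains. \emph{Ann. Appl. Probab.} 6 (1996), 695--750.

\bibitem{FGL} P.~A.~Ferrari, A.~Galves and C.~Landim. Rate of convergence to equilibrium of symmetric simple exclusion processes. \emph{Markov Process. Related Fields} 6 (2000), 73--88.

\bibitem{F} T.~Funaki. Equilibrium fluctuations for lattice gas. In \emph{It\^o's Stochastic Calculus and Probability Theory}, Springer, 1996, 63--72.

\bibitem{FUY} T.~Funaki, K.~Uchiyama and H.-T.~Yau. Hydrodynamic limit for lattice gas reversible under Bernoulli measures. In \emph{Nonlinear Stochastic PDEs}, IMA Vol. Math. Appl. 77, Springer, 1996, 1--40.

\bibitem{GGM2} A.~Giunti, C.~Gu and J.-C.~Mourrat. Quantitative homogenization of interacting particle systems. \emph{Ann. Probab.} 50 (2022), 1885--1946.

\bibitem{GGM1} A.~Giunti, Y.~Gu and J.-C.~Mourrat. Heat kernel upper bounds for interacting particle systems. \emph{Ann. Probab.} 47 (2019), 1056--1095.

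\bibitem{GM} A.~Giunti and J.-C.~Mourrat. Quantitative homogenization of degenerate random environments. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 54 (2018), 22--50.

\bibitem{GNO} A.~Gloria, S.~Neukamm and F.~Otto. Quantification of ergodicity in stochastic homogenization: optimal bounds via spectral gap on Glauber dynamics. \emph{Invent. Math.} 199 (2015), 455--515.

\bibitem{G} L.~Gross. Logarithmic Sobolev inequalities. \emph{Amer. J. Math.} 97 (1975), 1061--1083.

\bibitem{GY} C.~Gu and L.~Yang. Relaxation to equilibrium of conservative dynamics II: non-gradient exclusion processes. arXiv:2509.20797.

\bibitem{JLQY} E.~Janvresse, C.~Landim, J.~Quastel and H.-T.~Yau. Relaxation to equilibrium of conservative dynamics. I: Zero-range processes. \emph{Ann. Probab.} 27 (1999), 325--360.

\bibitem{KV} C.~Kipnis and S.~R.~S.~Varadhan. Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions. \emph{Comm. Math. Phys.} 104 (1986), 1--19.

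\bibitem{LOV} C.~Landim, S.~Olla and S.~R.~S.~Varadhan. Finite-dimensional approximation of the self-diffusion coefficient for the exclusion process. \emph{Ann. Probab.} 30 (2002), 483--508.

\bibitem{LY} C.~Landim and H.-T.~Yau. Convergence to equilibrium of conservative particle systems on $\Z^d$. \emph{Ann. Probab.} 31 (2003), 115--147.

\bibitem{Lig} T.~M.~Liggett. \emph{Interacting Particle Systems}. Springer, 1985.

\bibitem{M} J.-C.~Mourrat. Variance decay for functionals of the environment viewed by the particle. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 47 (2011), 294--327.

\bibitem{S} H.~Spohn. Tracer diffusion in lattice gases. \emph{J. Stat. Phys.} 59 (1990), 1227--1239.

\end{thebibliography}

\end{document}
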